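\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cyl}{\mathcal C}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\gn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Im}{\operatorname{Im}}

\title{Eigenfunctions and control for pseudointegrable billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This note concerns the regions of a flat billiard which no eigenfunction, and no solution of the Schr\"odinger equation, can avoid. Let $H\ge0$ be the Dirichlet or Neumann Laplacian. We say that an open set $V$ \emph{controls} the billiard in time $T$ if
\begin{equation}\label{obs}
\|u\|^2\le C\int_0^T\|e^{-itH}u\|^2_{L^2(V)}\,dt\qquad\text{for all }u\in L^2 .
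\end{equation}
For eigenfunctions this gives $\int_V|u|^2\ge c\int|u|^2$, with $c$ independent of the eigenvalue.

Building on Burq--Zworski \cite{BZ1,BZ2}, Marzuola \cite{Ma} proved the eigenfunction bound when $V$ surrounds an obstacle in a torus. He also excluded concentration on certain single trajectories of a slit torus. Hassell--Hillairet--Marzuola \cite{HHM} obtained the bound for neighbourhoods of the vertices of any polygon, and Ceki\'c--Georgiev--Mukherjee \cite{CGM} extended it to convex polyhedra. Qu--Duan \cite{QD} recently proved \eqref{obs} in convex polyhedra for large $T$. In these control estimates $V$ surrounds the singular set, so they do not decide whether eigenfunctions can concentrate on trajectories joining vertices. Marklof--Rudnick \cite{MR} showed that in a rational polygon a density one subsequence is equidistributed.

We first prove that a neighbourhood of the singular set controls a planar billiard in \emph{every} positive time (Theorem \ref{t:all}). Our main results dispense with that neighbourhood. They hold for all Veech billiards. These include the regular polygons, the right triangles with an angle $\pi/n$, the polygons tiled by squares, and the slit torus of \cite{Ma} when the slit is a rational fraction of the side.
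\begin{itemize}
\item Every weak limit of the densities $|u_n|^2$ of normalized eigenfunctions has a \emph{bounded density} (Theorem \ref{t:dens}). In particular no trajectory, diffractive or not, carries any mass. For such results on tori see \cite{Jk}.
\item An open set controls in every time as soon as it meets each channel of periodic orbits, even if it stays away from all vertices (Theorem \ref{t:ctrl}).
\item This condition is \emph{necessary and sufficient} for the regular $n$-gon and the right triangle with angle $\pi/n$, $n=8,12,16,\dots$ (Theorem \ref{t:iff}).
\end{itemize}
Necessity comes from solutions which stay in one channel (Theorem \ref{t:scar}). They are a time-dependent form of the superscars of Bogomolny--Schmit \cite{BS}; quasimodes of growing width were constructed in \cite{FU}. The condition is not necessary in every Veech billiard (Remark \ref{r:slit}). For polygons which are not Veech we prove only Theorem \ref{t:all}.

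Sections \ref{s:meas} and \ref{s:poly} follow the scheme of \cite{Ma,HHM}, with time-dependent measures as in \cite{Mac,AM}. The main new estimate is Proposition \ref{p:key}. In Proposition \ref{p:model} we borrow from Li--Zworski \cite{LZ} the idea of making a stretching parameter complex. They treat almost every stretched stadium, whereas our billiard is fixed.

\section{Semiclassical measures on flat surfaces}\label{s:meas}

Throughout, $H$ has compact resolvent and the solutions live on a smooth connected flat surface $X$. This is either a translation surface with its cone points removed, or the double of a billiard across the straight part of its boundary. In the second case solutions are extended by odd or even reflection. We begin with a standard reduction \cite{Le,BZ3}.

\begin{prop}\label{p:red}
Let $V$ be open and nonempty. Suppose that for each $T>0$, \eqref{obs} holds uniformly for small $h$ and for $u$ with spectrum in $[h^{-2}/4,4h^{-2}]$. Then $V$ controls in every time.
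\end{prop}

\begin{proof}
Let $\sum\varphi_j^2=1$ be a dyadic partition of unity and $u(t)=e^{-itH}u$. Then $\varphi_j(H)u(t)=\varphi_j(i\partial_t)u(t)$, and $\varphi_j(i\partial_t)$ commutes with restriction to $V$. Take $I\Subset(0,T)$ and $\vartheta\in C_c^\infty(0,T)$ equal to $1$ near $\bar I$. On $I$ we have $\varphi_j(i\partial_t)(1-\vartheta)u=O(2^{-j})\|(1+H)^{-1}u\|$. Applying the hypothesis on $I$ and summing in $j$ gives \eqref{obs} with the extra term $C\|(1+H)^{-1}u\|^2$.

Hence, for every $T>0$, the solutions vanishing on $(0,T)\times V$ form a finite dimensional space. It decreases with $T$, so it is constant on some intervals of arbitrarily small times. There it is invariant under $H$. Eigenfunctions are analytic and cannot vanish on $V$, so the space is zero. Compactness now removes the extra term.
\end{proof}

Thus, if $V$ fails to control in some time, there are $T>0$ and normalized solutions $u_h$, $h\to0$, with spectrum as above and
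\begin{equation}\label{bad}
\int_0^T\|u_h(t)\|^2_{L^2(V)}\,dt\to0 .
\end{equation}
A subsequence has a semiclassical measure $\mu\ge0$ on $(0,T)\times T^*X$, defined by
\[
\int\jap{a(t,z,hD_z)u_h,u_h}\,dt\to\int a\,d\mu .
\]
We recall its properties, which are local on $X$ \cite{GL,Mac,AM}. It projects to the weak limit of $|u_h|^2$ on $(0,T)\times X$ and does not charge the zero section. It is invariant, at fixed $t$, under the geodesic flow as long as that is defined. The same holds for eigenfunctions, without the variable $t$.

A \emph{cylinder} is an isometric immersion of $(0,w)_x\times(\R/L\Z)_y$ in $X$. Its orbits are the circles $x=\mathrm{const}$.

\begin{prop}\label{p:cyl}
If \eqref{bad} holds and a cylinder meets $V$, then $\mu$ gives no mass to the set of covectors along its orbits.
\end{prop}

\begin{proof}
Let $I'\Subset I$ and $\omega\subset J'\Subset J$ be bounded open intervals, and let $\varepsilon>0$. We claim that solutions of $iv_t+v_{xx}=0$ on $I\times J$ satisfy
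\begin{equation}\label{1d}
\|v\|^2_{I'\times J'}\le C_\varepsilon\|v\|^2_{I\times\omega}+\varepsilon\|v\|^2_{I\times J}.
\end{equation}
If not, there are normalized solutions tending to zero on $I\times\omega$ but not on $I'\times J'$. They tend weakly to zero by Holmgren's theorem. After a cutoff in $t$, their Fourier transforms in $t$ solve $-W''-EW=F$, with $F$ bounded in $L^2(dE\,dx)$. Variation of constants gives
\[
\|W\|_{J'}\le C\|W\|_\omega+C|E|^{-1/2}(\|W\|_J+\|F\|_J),\qquad |E|\ge1 .
\]
On bounded ranges of $E$ the functions $W$ are bounded in $H^1$, so they tend strongly to zero. This is a contradiction.

Now take $I\Subset(0,T)$ and $J\Subset(0,w)$, and choose $\omega$ so that every orbit over $\bar\omega$ meets $V$. Let $K\in C_c^\infty(\R)$ have integral one. Convolving $u_h$ in $x$ with $(\delta/h)K(\delta x/h)$ gives an exact solution over $J$ for small $h$. Apply \eqref{1d} to each of its Fourier modes in $y$, after removing the factor $e^{-it\eta^2}$, and sum.

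As $h\to0$ we obtain the same inequality for the measure $|\hat K(\xi/\delta)|^2\mu$, where $\xi$ is dual to $x$. As $\delta\to0$ this measure tends to $1_{\{\xi=0\}}\mu$, which vanishes over $\bar\omega$ by invariance. Finally let $\varepsilon\to0$.
\end{proof}

\section{Partially polygonal billiards}\label{s:poly}

Let $\Omega$ be a bounded connected open subset of the plane or of a flat torus. Let $Z\subset\partial\Omega$ be a nonempty closed set, outside which $\partial\Omega$ is locally a straight segment. For example, $Z$ may be the boundary of an obstacle, the tips of a slit, or the vertices of a polygon. In the Neumann case we assume that $H$ has compact resolvent.

\begin{thm}\label{t:all}
Every neighbourhood $V$ of $Z$ controls $\Omega$ in every time $T>0$.
\end{thm}

\begin{proof}
Suppose \eqref{bad} holds. Then $\mu\ne0$, and $\mu$ is carried by complete trajectories avoiding $V$. Remove from $\Omega$ finitely many small squares, in general position, which cover $Z$ and meet $\Omega$ only in $V$. What remains is a finite union of polygons, whose vertices have neighbourhoods in $V$.

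By \cite[\S4]{HHM}, trajectories which avoid a neighbourhood of the vertices of a polygon are periodic and lie in finitely many maximal cylinders of its double. A cylinder containing one of our trajectories reflects only on $\partial\Omega$. It meets $V$, because its boundary passes through a vertex. Proposition \ref{p:cyl} gives $\mu=0$, a contradiction.
\end{proof}

\section{Pseudointegrable billiards}\label{s:veech}

A rational polygon $P$ unfolds to a translation surface $M$ with a finite group $\mathsf G$ of isometries, $P=M/\mathsf G$. The Neumann and Dirichlet Laplacians of $P$ are the Friedrichs Laplacian $H$ of $M$, restricted to functions with $u\circ\gamma=u$ and $u\circ\gamma=(\det\gamma)u$ respectively. Let $\Sigma$ be the set of points of angle larger than $2\pi$. We assume $\Sigma\neq\emptyset$, since otherwise $M$ is a torus. From now on cylinders are maximal, and their images in $P$ are called \emph{channels}.

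We call $M$ and $P$ \emph{Veech} if the derivatives of the affine automorphisms of $M$ form a lattice in $SL_2(\R)$; see \cite{V1,V2,GJ} for the examples in the introduction. By \cite{V1}, each direction is then of one of two kinds.
\begin{itemize}
\item It contains no saddle connection, and its flow is minimal and uniquely ergodic.
\item It is \emph{periodic}: $M$ is a finite union of cylinders and saddle connections in that direction.
\end{itemize}
The periodic directions are countable and form finitely many orbits under the automorphisms. Each is fixed by a parabolic automorphism which twists its cylinders. In particular the areas of cylinders take finitely many values.

\begin{thm}\label{t:dens}
Let $M$ be a Veech surface. There is a constant $C$ such that, for any normalized eigenfunctions $u_n$ with eigenvalues tending to infinity and any closed set $K\subset M$,
\[
\limsup_{n\to\infty}\int_K|u_n|^2\le C\operatorname{area}(K).
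\]
\end{thm}

\begin{thm}\label{t:ctrl}
An open set which meets every cylinder of a Veech surface controls it in every time $T>0$.
\end{thm}

Both theorems pass to Veech billiards, with either boundary condition. Since the areas of channels are bounded below, every open set whose complement has small enough area controls.

Fix a periodic direction and make it vertical. Let $\Gamma$ be the graph of vertical saddle connections, oriented upwards. Each vertical cylinder has two \emph{sides}, which are closed paths in $\Gamma$. We write $L_\alpha$ for the length of a side $\alpha$, and $w_\alpha$ for the width of its cylinder. Each edge lies on two sides. At a vertex, the sides join each incoming edge to the two neighbouring outgoing edges. Hence any two edges of a component of $\Gamma$ are linked by a chain of sides. For a cycle $\gamma$ put $\ell(\gamma)=\int_\gamma dy$.

\begin{prop}\label{p:arith}
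If $\gamma$ is a cycle in a component $\Gamma_0$ of $\Gamma$, then $\ell(\gamma)$ is a rational combination of the lengths of the sides in $\Gamma_0$.
\end{prop}

\begin{proof}
This is immediate for surfaces tiled by squares. In general we use M\"oller's theorem \cite[\S2]{Mo}: the $r$ Galois conjugates of the plane spanned by $[dx],[dy]$ have as direct sum the complexification of a subspace $\mathbb W\subset H^1(M;\Q)$, which is a sub-Hodge structure along the whole Teichm\"uller curve.

Stretch the vertical cylinders to infinite width. The limit is the stable curve with their core curves pinched. One of its normalized components, $X_0$, retracts to $\Gamma_0$ after removal of the nodes. Let $\mathcal N$ be the logarithm of the twist. It is nonzero on each of the $r$ planes, so $\dim\mathcal N\mathbb W=r$. Its image is spanned by duals of core curves, which vanish on cycles in $\Gamma$.

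The limit Hodge filtration $F^1$ \cite{Sc} consists of the stable forms, which have at most simple poles at the nodes. It meets $\mathbb W_{\mathbb C}$ in dimension $r$. It meets the image of $\mathcal N$ trivially, since a stable form with no periods on $\Gamma$ is zero. Thus $\mathbb W_{\mathbb C}=(F^1\cap\mathbb W_{\mathbb C})\oplus\mathcal N\mathbb W_{\mathbb C}$, and every class in $\mathbb W$ has the same periods on $\Gamma_0$ as some stable form. If the class vanishes on the sides in $\Gamma_0$, this form is holomorphic on $X_0$ with real periods, hence zero there.

Apply this to $\phi\circ[dy]\in\mathbb W$, where $\phi:\R\to\Q$ is any $\Q$-linear map vanishing on those $L_\alpha$. We get $\phi(\ell(\gamma))=0$.
\end{proof}

Let $(H-\lambda^2)u=F$ with $\lambda\ge1$, and put $\gn u=\|u\|+\|F\|$. In a vertical cylinder write $u=\sum v_\eta(x)e^{i\eta y}$, $\eta\in(2\pi/L)\Z$. Then $-v_\eta''+\kappa^2v_\eta=F_\eta$, where $\kappa^2=\eta^2-\lambda^2$. Put
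\[
m_\eta^2=\frac1w\int_0^w\big(|v_\eta|^2+w^4|F_\eta|^2\big)\,dx .
\]
We call the mode \emph{evanescent} if $\kappa^2>w^{-2}$, and then take $\kappa>0$. Measuring $x$ from a side $\alpha$, let $g_{\alpha\eta}=v_\eta(0)$ and $f_{\alpha\eta}=v_\eta'(0)$. These are the Fourier coefficients of the Cauchy data $g_\alpha,f_\alpha$.

Scaling to $w=1$ and solving the equation gives the following bounds, with absolute constants. If the mode is not evanescent,
\begin{equation}\label{osc}
|v(x)|+\frac{|v'(x)|}{|\kappa|+1/w}\le Cm .
\end{equation}
If it is evanescent,
\begin{equation}\label{ev}
\begin{gathered}
|v(x)|\le|v(0)|e^{-\kappa x}+|v(w)|e^{-\kappa(w-x)}+Cm,\\
|f+\kappa g|\le Cm/w,\qquad |g|\le C(\kappa w)^{1/2}m .
\end{gathered}
\end{equation}
The weak form of the equation on $M$ gives
\begin{equation}\label{flux}
\sum_\alpha L_\alpha\sum_\eta f_{\alpha\eta}\overline{\psi_{\alpha\eta}}=0
\end{equation}
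whenever $\psi$ is the trace on $\Gamma$ of an $H^1$ function. In particular, in the interior of an edge with sides $\alpha,\beta$, we have $g_\alpha=g_\beta$ and $f_\alpha=-f_\beta$ as distributions.

Only evanescent modes can concentrate on $\Gamma$. The next proposition removes the factor $(\kappa w)^{1/2}$ from \eqref{ev} for those near the threshold $\eta=\lambda$.

\begin{prop}\label{p:key}
Let $\Gamma_0$ be a component of $\Gamma$, and suppose $\lambda^{-1/2}\le w_\alpha\le\lambda^{1/2}$ for its sides. Write $\sigma=\eta-\lambda$ and $B=\sup_{\alpha,\eta}m_{\alpha\eta}/\jap\sigma$. Then
\[
|g_{\alpha\eta}|\le CB\jap\sigma^4,\qquad |f_{\alpha\eta}|\le CB\lambda^{1/2}\jap\sigma^5 .
\]
The constant depends only on $\Gamma_0$, with its lengths and sides, and not on the widths.
\end{prop}

\begin{proof}
1. Call a mode \emph{active} if it is evanescent and $0<\sigma\le\lambda$. Define
\[
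G_\alpha(z)=\sum_{\text{active}}g_{\alpha\eta}e^{i\sigma z},\qquad
A=\max_\alpha\sup_{0<\Im z\le1}(\Im z)^4|G_\alpha(z)| .
\]
Since $|\kappa|\le2\lambda^{1/2}\jap\sigma$, all modes satisfy $|g|\le CB\lambda^{1/2}\jap\sigma^{3/2}$. Evanescent modes which are not active have $|\sigma|>\lambda$. Active modes have $\kappa=(2\lambda\sigma)^{1/2}+O(\sigma^{3/2}\lambda^{-1/2})$. So \eqref{osc} and \eqref{ev} give
\begin{equation}\label{rem}
e^{-i\lambda y}g_\alpha=G_\alpha+R_\alpha,\qquad
(2\lambda)^{-1/2}e^{-i\lambda y}f_\alpha=-D^{1/2}G_\alpha+S_\alpha ,
\end{equation}
where $R_\alpha$ and $S_\alpha$ have coefficients $O(B\jap\sigma^3)$. Here $D^{1/2}$ multiplies $e^{i\sigma z}$ by $\sigma^{1/2}$, so that
\begin{equation}\label{half}
D^{1/2}G(z)=\frac1{2\sqrt\pi}\int_0^\infty\big(G(z)-G(z+ir)\big)r^{-3/2}\,dr .
\end{equation}
Integration along $\Im z=1/\jap\sigma$ bounds the active coefficients by $CA\jap\sigma^4$. It therefore suffices to prove $A\le CB$. Suppose that $B/A\to0$ along a sequence, in which $\lambda$ and the widths may vary. We pass to subsequences freely.

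2. Let $e=\{0<y<\ell_e\}$ be an edge. Let $G^\pm$ be the functions of its two sides, formed with this coordinate $y$. Take $y_0\in[0,\ell_e]$, and either $t=1$ or $t\to0$. Put
\[
\Phi^\pm(\zeta)=t^4G^\pm(y_0+t\zeta)/A .
\]
We claim that $\Phi^+$ and $\Phi^-$ converge in $\Im\zeta>0$ to the same constant.

The maximum principle gives $|\Phi^\pm|\le\max((\Im\zeta)^{-4},t^4)$. So these functions converge locally uniformly. By \eqref{half}, so do $D^{1/2}\Phi^\pm$, with a similar polynomial bound. These bounds imply that the boundary values converge as distributions.

The rescaled edge contains a fixed interval. Pairing $R_\alpha$ or $S_\alpha$ with $t^{-1}\varphi((y-y_0)/t)$, for a test function $\varphi$, gives $O(Bt^{-4})$. Hence \eqref{rem} and the matching conditions show that
\[
\Phi^+-\Phi^-\to0,\qquad D^{1/2}(\Phi^++\Phi^-)\to0
\]
on that interval. A holomorphic function whose boundary value vanishes on an interval is zero. So both limits hold in the whole half plane. By \eqref{half} the first gives $D^{1/2}(\Phi^+-\Phi^-)\to0$, and therefore $D^{1/2}\Phi^\pm\to0$. Applying \eqref{half} once more gives $(\Phi^\pm)'\to0$, which proves the claim.

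Choose $e$ and $y_0+it$ at which the supremum defining $A$ is attained up to a factor $2$. If $t\to0$, the limiting constant would be nonzero and also bounded by $(\Im\zeta)^{-4}$, which is impossible. So $t$ is bounded below. Using the claim with $t=1$ on every edge, we find $G^\pm/A\to c_e$, where the constants $c_e$ are not all zero.

3. If $e'$ follows $e$ on a side, then $c_{e'}=c_e\lim e^{i\lambda\ell_e}$. Thus all $c_e$ have the same modulus $c>0$, and all edges leaving a vertex $p$ have the same constant $c_p$. Also $e^{i\lambda\ell(\gamma)}\to1$ for every cycle $\gamma$ in $\Gamma_0$.

Since $G_\alpha/A$ tends to a nonzero constant, each side has an active frequency $\eta_\alpha=\lambda+\sigma_\alpha$ with $\sigma_\alpha\to0$. Moreover $g_{\alpha\eta_\alpha}/A$ tends to that constant, which we call $c_\alpha$. Put $\sigma_*=\max\sigma_\alpha>0$. We have $\lambda L_\alpha\equiv-\sigma_\alpha L_\alpha$ modulo $2\pi$. Together with $e^{i\lambda\ell(\gamma)}\to1$, Proposition \ref{p:arith} gives
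\[
\operatorname{dist}(\lambda\ell(\gamma),2\pi\Z)=O(\sigma_*).
\]
Using a spanning tree, choose unimodular numbers $b_p\to c_p/c$ such that $b_q=b_pe^{i\lambda\ell_e+i\delta_e}$ with $\delta_e=O(\sigma_*)$, for each edge $e$ from $p$ to $q$. On $e$ set
\[
\psi=b_p\exp\big(i\lambda y+i\delta_e\rho_e(y)\big),
\]
where $\rho_e$ is a fixed smooth function equal to $0$ near $p$ and to $1$ near $q$. Then $\psi$ is continuous on $\Gamma_0$. On the side $\alpha$, the function $e^{-i\eta_\alpha y}\psi$ is smooth and periodic, tends to $c_\alpha/c$, and has all its derivatives $O(\sigma_*)$. So $\psi_{\alpha\eta}=O(\sigma_*\jap\sigma^{-7})$ for $\eta\ne\eta_\alpha$.

For all modes $f_{\alpha\eta}=O(A\lambda^{1/2}\jap\sigma^5)$. By \eqref{ev}, $f_{\alpha\eta_\alpha}=-\kappa_\alpha A(c_\alpha+o(1))$, where $\kappa_\alpha^2=\eta_\alpha^2-\lambda^2$. Hence \eqref{flux} reads
\[
\sum_\alpha L_\alpha\kappa_\alpha(c+o(1))=O(\lambda^{1/2}\sigma_*).
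\]
But $\max\kappa_\alpha\ge(2\lambda\sigma_*)^{1/2}$ and $\sigma_*\to0$. This is a contradiction.
\end{proof}

\begin{prop}\label{p:strip}
Fix a periodic direction and $0\le b<1$. Let $S$ be the sum of $m_\eta^2$ over all its cylinders and all $|\eta|\ge b\lambda$. For each of these cylinders and each interval $J\subset(0,w)$,
\[
\sum_{|\eta|\ge b\lambda}\int_J|v_\eta|^2\,dx\le C_0|J|S+o(1)\gn u^2,\qquad\lambda\to\infty .
\]
Here $C_0$ depends only on $M$, and $o(1)$ is uniform in $u$ and $J$.
\end{prop}

\begin{proof}
An affine map multiplies all lengths in a given direction by the same factor. So after a dilation of $M$, which does not change $m_\eta$, the components of $\Gamma$ belong to a finite list. The constant of Proposition \ref{p:key} is thus independent of the direction. We apply that proposition to $u$ and to $\bar u$. In both cases $B^2\le S+O(\lambda^{-2})\gn u^2$.

By \eqref{osc} and \eqref{ev}, only the terms $ge^{-\kappa x}$ of evanescent modes need attention. Put $d=|\eta|-\lambda$ and $K=\lambda^{1/20}$. Each side has at most two such modes with $d\le\pi/L$, and they contribute at most $CB^2|J|$. The remaining constants may depend on the direction.

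The modes with $\pi/L<d\le K$ have $\kappa\ge c\lambda^{1/2}$. They contribute at most
\[
\sum|g|^2/\kappa\le CK^9\lambda^{-1/2}\gn u^2 .
\]
For the others, take $\psi=u|_\Gamma$ in \eqref{flux}. With \eqref{osc} and \eqref{ev} this gives $\sum_{\text{evanescent}}\kappa|g|^2\le C\lambda\gn u^2$. Since $\kappa^2\ge2\lambda K$ for $d>K$, these modes contribute at most $CK^{-1}\gn u^2$.
\end{proof}

The case $b=0$ shows that for each periodic direction
\begin{equation}\label{collar}
\int_{\operatorname{dist}(\cdot,\Gamma)<\varepsilon}|u|^2\le(C\varepsilon+o(1))\gn u^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:dens}]
Let $\mu$ be a semiclassical measure of the sequence. By \eqref{collar}, no mass accumulates on a saddle connection or at a cone point. So $\mu$ is a probability measure which projects to the weak limit of $|u_n|^2$. Decompose it according to direction. By unique ergodicity, the part in nonperiodic directions projects to a multiple of area.

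Let $\mu_\theta$ be the part in a pair $\pm\theta$ of periodic directions, and $|\mu_\theta|$ its mass. Since $F=0$, the contribution of a cylinder to $S$ is $\|1_{|D_y|\ge b\lambda}u_n\|^2$ on that cylinder, divided by its area. These areas are bounded below, and no mass lies on $\Gamma$. Hence $\lim_{b\to1}\limsup_nS\le C|\mu_\theta|$. Proposition \ref{p:strip} then shows that the mass of $\mu_\theta$ over $J\times\R/L\Z$ is at most $C|J|L|\mu_\theta|$.

As $\mu_\theta$ is invariant in $y$, its projection has density at most $C|\mu_\theta|$, with $C$ independent of $\theta$. Summing over $\theta$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ctrl}]
Suppose \eqref{bad} holds, and let $\vartheta\in C_c^\infty(\R)$ equal $1$ on $[0,T]$. The Fourier transform $\hat u(E)$ in $t$ of $\vartheta u_h$ is negligible for $E<h^{-2}/8$. Both $\hat u(E)$ and $(H-E)\hat u(E)$ are bounded in $L^2(dE;L^2(M))$. Integrating \eqref{collar} in $E=\lambda^2$ shows that no mass accumulates on saddle connections or at cone points. In particular $\mu\ne0$.

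In a nonperiodic direction every orbit meets $V$, so $\mu$ vanishes there. In each of the countably many periodic directions, $\mu$ vanishes on the cylinders by Proposition \ref{p:cyl}. Hence $\mu=0$, a contradiction.
\end{proof}

\section{Concentration in a cylinder}\label{s:scar}

Let $\cyl$ be a vertical cylinder, of width $w$ and circumference $L$. We call it \emph{opaque} if each component of $\Gamma$ containing one of its sides has a cycle with $\ell(\gamma)\notin L\Z$. For $p=1,2$ put
\[
\lambda_n=\frac{2\pi n}L,\quad\nu_p=\Big(\frac{p\pi}w\Big)^2,\quad E_{n,p}=\lambda_n^2+\nu_p,\quad
\varphi_{n,p}=e^{i\lambda_ny}\sin\Big(\frac{p\pi x}w\Big)1_\cyl .
\]

\begin{thm}\label{t:scar}
Let $\cyl$ be an opaque cylinder in a Veech surface, and suppose that the perpendicular direction is periodic. Then, along some sequence $n\to\infty$,
\[
\|e^{-itH}\varphi_{n,p}-e^{-itE_{n,p}}\varphi_{n,p}\|\to0,\qquad p=1,2,
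\]
locally uniformly in $t$.
\end{thm}

We compare $H-\lambda_n^2$ with the paraxial operator $D_x^2+s^2D_y$, for a fixed large $s$. The integers $n$ are chosen so that waves crossing the cylinders acquire the same phases for both operators.

Fix coordinates in every vertical cylinder. Across an edge, the two coordinates $y$ differ by a constant. Let $a_1,a_2,\dots$ be the finite list of these constants and of the circumferences. The points $\chi_n=(e^{i\lambda_na_k})_k$ are the powers of $\chi_1$, so they are equidistributed in a closed subgroup $\mathbb G$ of a torus.

The function $e^{-i\lambda_ny}u$ is a section of a flat unitary line bundle on $M$, whose transition factors are determined by $\chi_n$. The same rule defines a bundle $\mathcal L_\chi$ for every $\chi\in\mathbb G$. Its sections have expansions $\sum U_j(x)e^{i\sigma_jy}$ in each cylinder, and for $\chi=\chi_n$ the $\sigma_j$ are the numbers $\eta-\lambda_n$. We let $j$ label both the cylinder and the mode, and write $w_j,L_j$ for the dimensions of the cylinder.

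By opacity, $\mathcal L_{\chi_1}$ has nontrivial holonomy on each component of $\Gamma$ bounding $\cyl$. Choose a small connected open set $O\subset\mathbb G$ on which this remains true, and on which each $\sigma_j$ is an affine function that vanishes either identically or nowhere. Fix $\chi\in O$.

\begin{prop}\label{p:phase}
For every $s>0$ there is a sequence $n\to\infty$ along which $\chi_n\to\chi$ and, for each $j$,
\[
w_j\sqrt{2\lambda_n|\sigma_j(\chi_n)|}-w_js\sqrt{|\sigma_j(\chi)|}\to0\pmod{2\pi}.
\]
\end{prop}

\begin{proof}
By a diagonal argument it suffices to treat finitely many $j$. For an integer vector $r$ put $f_r=\sum r_jw_j|\sigma_j|^{1/2}$. Both vectors of phases lie in the closed subgroup annihilated by all $r$ with $f_r\equiv0$ on $O$. By Weyl's criterion it is enough to show that
\[
\sum_{N<n\le2N}\psi(\chi_n)\exp\big(i\sqrt{2\lambda_n}\,f(\chi_n)\big)=o(N)
\]
for $\psi\in C_c^\infty(O)$ and $f=f_r\not\equiv0$. For constant $f$ this is classical, after expanding $\psi$ in characters.

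Otherwise, merge the terms of $f$ with proportional $\sigma_j$ and discard those which cancel. Let $\beta\in\R^d$ list the ratios $L_j/L$ for the remaining nonconstant $\sigma_j$. These ratios are irrational, and they are algebraic \cite{KS}. The corresponding $\sigma_j(\chi_n)$ are affine functions of the respective coordinates of $\theta_n=n\beta\bmod\Z^d$. So $f$ is a function on an open subset of the closure of $\Z\beta$. For any unit tangent vector $v$ to this group and any $k\ge1$, the analytic function $\partial_v^kf$ is not identically zero, since its terms have distinct branch loci. Expanding $\psi$ in characters, we may replace $\psi(\chi_n)$ by $\psi_1(\theta_n)e^{ian}$, where $\psi_1$ is a smooth cutoff and $a\in\R$.

Fix a small $\delta>0$. By the theorems of Dirichlet and Liouville, there is $q\le N^\delta$ such that $\epsilon=q\beta\bmod\Z^d$ satisfies $N^{-C\delta}\le|\epsilon|\le CN^{-\delta/d}$. Choose $k$ with $|\epsilon|^2<N^{1/2}|\epsilon|^k\le|\epsilon|$. Then $k\ge3$ and $k$ is bounded. We may assume that $k$ is fixed and $\epsilon/|\epsilon|\to v$.

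Up to $o(N)$ terms, split $(N,2N]$ into progressions $n_0+qm$ of length $K=\lfloor\rho/|\epsilon|\rfloor$, with $\rho$ small. On each of them $\psi_1$ is constant up to $O(\rho)$. Since $qK=o(N^{1/2})$, the phase equals
\[
\sqrt{2\lambda_{n_0}}\,f(\theta_{n_0}+m\epsilon)+(\text{an affine function of }m)+o(1).
\]
Take $c$ small and then $\rho$ small. By equidistribution of $\theta_n$, the progressions which meet both $\operatorname{supp}\psi_1$ and $\{|\partial_v^kf|<c\}$ form an arbitrarily small proportion. On every other progression meeting $\operatorname{supp}\psi_1$, the $k$-th derivative of the main term has a fixed order of magnitude, between $K^{-2}$ and $K^{-1}$. Van der Corput's $k$-th derivative test \cite[Theorem 5.13]{Ti} bounds its exponential sum by $o(K)$.
\end{proof}

For $\tau>0$ let $\mathcal A_\tau=D_x^2+\tau^{-1}D_y$, acting on $L^2$ sections of $\mathcal L_\chi$ over $M\setminus\Sigma$ with its maximal domain. On each \emph{horizontal} cylinder, conjugation by $e^{i\tau yD_x^2}$ turns it into $\tau^{-1}D_y$. So elements of the domain have $L^2$ traces on the tops and bottoms of these cylinders. The only condition is that these traces match, and the matching is a unitary map from the tops to the bottoms. Hence $\mathcal A_\tau$ is self-adjoint.

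Let $\varphi_p=\sin(p\pi x/w)1_\cyl$, regarded as a section with frequency $\sigma=0$. Let $Q(t)=t/\jap t$.

\begin{prop}\label{p:model}
There is a sequence $\tau\to0$ along which $\|Q(\mathcal A_\tau-\nu_p)\varphi_p\|\to0$ for $p=1,2$.
\end{prop}

\begin{proof}
Put $z=\nu_p+i$. In a small sector $-\theta_0\le\arg\tau\le0$ we have $\Im(\tau(\xi^2-z))\le-c|\tau|$ for all real $\xi$. Therefore the equation
\[
D_yW_\tau+\tau(D_x^2-z)W_\tau=\tau\varphi_p
\]
evolves upwards through the horizontal cylinders by strict contractions. A Neumann series gives a unique solution with matching traces. It is holomorphic in $\tau$, continuous up to the positive axis, and equal there to $(\mathcal A_\tau-z)^{-1}\varphi_p$. The energy identity
\[
\Im\jap{\tau(D_x^2-z)W_\tau,W_\tau}=\Im\jap{\tau\varphi_p,W_\tau}
\]
shows that $W_\tau$ is bounded in the sector, and that $\partial_xW_\tau$ is bounded on each ray $\arg\tau<0$.

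Let $W$ be a weak limit as $\tau\to0$ on such a ray. Then $D_yW=0$ and $\partial_xW\in L^2$. So the traces of $W$ agree across the edges and define a parallel section over $\Gamma$. By the choice of $O$, this section vanishes on both sides of $\cyl$. The mode $\sigma=0$ of $W_\tau$ on $\cyl$ solves $-v''-zv=\varphi_p$, and hence $W=i\varphi_p$ on $\cyl$.

Thus $\jap{W_\tau,\varphi_p}\to i\|\varphi_p\|^2$ on each such ray. Deforming the contour and using bounded convergence, we get
\[
\int_1^2\jap{W_{r\tau},\varphi_p}\,d\tau\to i\|\varphi_p\|^2\qquad\text{as }r\to0 .
\]
For real $\tau$ we have $\Im\jap{W_\tau,\varphi_p}=\|\varphi_p\|^2-\|Q(\mathcal A_\tau-\nu_p)\varphi_p\|^2$. Summing over $p$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:scar}]
Fix $s\ge1$ and $\tau=s^{-2}$, and take $n$ as in Proposition \ref{p:phase}. Let $u_n$ satisfy $\gn{u_n}\le1$, with $\lambda=\lambda_n$. We claim that, along a subsequence, there is $U$ such that
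\begin{equation}\label{transfer}
\|U\|+\|\mathcal A_\tau U\|\le C,\qquad
\jap{(H-E_{n,p})u_n,\varphi_{n,p}}\to\jap{(\mathcal A_\tau-\nu_p)U,\varphi_p},
\end{equation}
with $C$ independent of $s$.

1. By Proposition \ref{p:key} we may assume that, on each side, the coefficients of the Dirichlet data of $u_n$ converge, and so do those of the inward Neumann data divided by $\sqrt{2\lambda_n}$. Call the limits $g_j,f_j$ on the left side of a cylinder and $\tilde g_j,\tilde f_j$ on the right. The uniform polynomial bounds allow us to pass to the limit in the matching conditions.

For $\sigma_j<0$ set
\[
U_j=g_j\cos(s|\sigma_j|^{1/2}x)+f_j|\sigma_j|^{-1/2}\sin(s|\sigma_j|^{1/2}x).
\]
The corresponding mode of $u_n$ oscillates with wave number $\sqrt{2\lambda_n|\sigma_j(\chi_n)|}+o(1)$, and the effect of its source term tends to zero. By Proposition \ref{p:phase}, $U_j$ therefore has the data $(\tilde g_j,s\tilde f_j)$ on the right. By \eqref{osc}, $\sum\sup|U_j|^2\le C$ for these modes.

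For $\sigma_j\ge0$, \eqref{osc} and \eqref{ev} give $f_j=-\sqrt{\sigma_j}\,g_j$ and $\tilde f_j=-\sqrt{\sigma_j}\,\tilde g_j$. With a fixed cutoff $\vartheta$ equal to $1$ near $0$ and of small support, set
\[
U_j=g_j\vartheta(x)e^{-s\sqrt{\sigma_j}x}+\tilde g_j\vartheta(w_j-x)e^{-s\sqrt{\sigma_j}(w_j-x)} .
\]
The distribution $U=\sum U_je^{i\sigma_jy}$ has matching Cauchy data $(g,sf)$ on all edges. So $\mathcal A_\tau U$, computed on $M\setminus\Sigma$, consists only of terms containing derivatives of $\vartheta$. Their exponential decay gives $\|\mathcal A_\tau U\|\le C$.

2. It remains to bound the modes with $\sigma_j>0$ in $L^2$. Let $\Pi(D_y)$ be a smooth Fourier multiplier equal to $1$ at all positive $\sigma_j$ and to $0$ near $(-\infty,0]$. The data $g^\pm,f^\pm$ of the two sides of an edge satisfy $\Pi f^\pm=-D^{1/2}\Pi g^\pm$. On the edge, $g^+=g^-$ and $f^+=-f^-$. By pseudolocality, both the sum and the difference of $D^{1/2}\Pi g^+$ and $D^{1/2}\Pi g^-$ are smooth on the open edge, with uniform bounds.

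The symbols $\sigma^{-1/2}e^{-r\sqrt\sigma}$, cut off near zero, are bounded in $S^0$ for $r\ge0$. Hence $e^{-rD^{1/2}}\Pi g^\pm$ is bounded on compact subsets of the open edge, uniformly in $r$.

The middle third of a horizontal cylinder crosses $\Gamma$ only in such compact subsets. So $U$ is uniformly bounded in $L^2$ there. Duhamel's formula for $D_y+\tau D_x^2$ extends the bound to the whole horizontal cylinder. Thus $\|U\|\le C$.

3. Integration by parts shows that both pairings in \eqref{transfer} equal
\[
L\frac{p\pi}w\big((-1)^pv(w)-v(0)\big),
\]
where $v$ is the mode $\sigma=0$ in $\cyl$ of $u_n$, respectively of $U$. This proves \eqref{transfer}.

Now take $u_n=c\jap{H-E_{n,p}}^{-2}(H-E_{n,p})\varphi_{n,p}$, with a small constant $c$. Then \eqref{transfer} gives
\[
\limsup_n\|Q(H-E_{n,p})\varphi_{n,p}\|^2\le C\|Q(\mathcal A_\tau-\nu_p)\varphi_p\| .
\]
By Proposition \ref{p:model} the right side can be made arbitrarily small, for both $p$ at once. A diagonal choice of $n$ makes the left side zero. Since $|e^{-itE}-1|\le C\jap t|Q(E)|$, the theorem follows.
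\end{proof}

\section{Applications}\label{s:app}

\begin{thm}\label{t:iff}
Let $P$ be the regular $n$-gon or the right triangle with an angle $\pi/n$, where $n\ge8$ is divisible by $4$. Impose Dirichlet or Neumann conditions. For an open set $V\subset P$ the following are equivalent:
\begin{enumerate}
\item $V$ controls $P$ in some time;
\item $V$ controls $P$ in every time $T>0$;
\item $V$ meets every channel of $P$.
\end{enumerate}
\end{thm}

\begin{proof}
In view of Theorem \ref{t:ctrl}, we need only show that (1) implies (3).

Let $M_n$ be the regular $n$-gon with opposite sides identified. It is a Veech surface with one cone point, and in each periodic direction it has two cylinders of incommensurable circumferences \cite{V1,V2}. Rotation by $\pi/2$ is a symmetry of $M_n$, so the perpendicular of a periodic direction is periodic.

The triangle unfolds to $M_n$. The polygon unfolds to a cover of $M_n$ branched only over the cone point, which has the same periodic directions. In either case every component of $\Gamma$ contains a lift of every side of $M_n$, and hence two sides of incommensurable lengths. So all cylinders are opaque.

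Suppose that $V$ misses the image of a cylinder $\cyl$. Consider the four dimensional space spanned by $\varphi_{k,p}$ and $\bar\varphi_{k,p}$, $p=1,2$, with $k\to\infty$ as in Theorem \ref{t:scar}. The stabilizer of $\cyl$ in $\mathsf G$ acts on this space. A nontrivial element either reverses $y$, and exchanges the frequencies $\pm\lambda_k$, or reverses only $x$, and acts with opposite signs for $p=1,2$. In both cases its trace is zero. The representation is thus a multiple of the regular one. So the space contains a unit vector transforming by the character which defines the boundary condition.

Symmetrize this vector over $\mathsf G$. Its translates to distinct cylinders have disjoint supports, or oscillate in different directions and are asymptotically orthogonal. We obtain data on $P$ with norms bounded below. By Theorem \ref{t:scar}, the right side of \eqref{obs} tends to zero for these data, for every $T$.
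\end{proof}

\begin{rem}\label{r:slit}
Opacity cannot be dropped from Theorem \ref{t:scar}, and Theorem \ref{t:iff} does not hold for all Veech billiards. Let $P$ be the unit square torus with a vertical Dirichlet slit of rational length less than one. Let $\cyl$ be the channel of lines of slope one which avoid the slit, and let $V=P\setminus\bar\cyl$. We claim that $V$ controls $P$ in every time.

Let $r$ be the reflection in the line of the slit. The odd part of a solution solves the equation on the whole torus. By Jaffard's theorem \cite{Ja} it is controlled by the nonempty open set $V\cap rV$. The even part is then controlled on $V$, and hence on $V\cup rV$. A trajectory avoiding $V\cup rV$ would be parallel to both $\cyl$ and $r\cyl$, which is impossible. So $V\cup rV$ meets every channel, and Theorem \ref{t:ctrl} proves the claim.
\end{rem}

\begin{rem}
Theorem \ref{t:scar} concerns solutions of the Schr\"odinger equation. We do not prove that individual eigenfunctions concentrate in a channel. We also do not know whether its hypothesis on the perpendicular direction is needed, or whether Theorem \ref{t:ctrl} holds for every rational polygon.
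\end{rem}

\end{document}
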